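\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Ga}{\Gamma}
\newcommand{\La}{\Lambda}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\dist}{\operatorname{d}}
\newcommand{\Tc}{\mathcal{T}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Wc}{\mathcal{W}}
\newcommand{\ML}{\mathcal{ML}}
\newcommand{\PMF}{\mathcal{PMF}}
\newcommand{\UE}{\mathcal{UE}}
\newcommand{\msf}{\mathsf{m}}
\newcommand{\Gsf}{\mathsf{G}}
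\newcommand{\Lsf}{\mathsf{L}}
\newcommand{\Msf}{\mathsf{M}}
\newcommand{\Asf}{\mathsf{A}}
\newcommand{\Nsf}{\mathsf{N}}
\newcommand{\lf}{\mathfrak{l}}
\newcommand{\bd}{\partial_\infty\Gamma}
\newcommand{\abs}[1]{\left|#1\right|}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\ip}[1]{\langle #1\rangle}

\begin{document}

\title[Singularity of stationary measures for mapping class groups]{Singularity of stationary and Patterson--Sullivan measures for subgroups of mapping class groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Kaimanovich and Masur conjectured that the stationary measure of a finitely supported random walk on a non-elementary subgroup of a mapping class group is singular to all Patterson--Sullivan measures. In this paper we prove the conjecture for every subgroup, with the possible exception of word hyperbolic groups which embed quasi-isometrically in Teichm\"uller space and have no quasi-convex subgroup of codimension one. We know of no subgroup of this kind. In particular, the conjecture holds for (1) all subgroups which are not word hyperbolic and (2) all free groups, surface groups, and cubulated groups. We also prove the generalized singularity conjecture of Kim and Zimmer for cubulated word hyperbolic subgroups of split semisimple Lie groups.
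\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Fix a closed connected oriented surface $\Sigma$ of genus at least two and a point $o$ in its Teichm\"uller space $(\Tc,\dist_\Tc)$. A non-elementary subgroup $\Ga$ of the mapping class group $\Mod(\Sigma)$ has two natural kinds of quasi-invariant measures on Thurston's boundary $\PMF$.

The first kind comes from the geometry of $\Tc$. A Borel probability measure $\mu$ on $\PMF$ is a \emph{coarse Patterson--Sullivan measure} for $\Ga$ of dimension $\delta\ge0$ if it is quasi-invariant and there is $C\ge1$ with
\begin{equation}\label{eqn:PS}
C^{-1}\le \frac{d\gamma_*\mu}{d\mu}(\lambda)\left(\frac{\Ext_{\gamma o}(\lambda)}{\Ext_{o}(\lambda)}\right)^{\delta/2}\le C
\end{equation}
for all $\gamma\in\Ga$ and $\mu$-a.e.\ $\lambda$. Here $\Ext$ is extremal length.

The second kind comes from random walks. \emph{Throughout the paper, $\msf$ is a finitely supported probability measure whose support generates $\Ga$ as a semigroup.} Kaimanovich--Masur \cite{KM96} proved that $\PMF$ carries a unique $\msf$-stationary measure $\nu$. It is the hitting measure of the walk, and it is concentrated on the set $\UE$ of minimal uniquely ergodic foliations. They also suggested that the two kinds of measures are always different.

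\begin{conjecture}[Kaimanovich--Masur \cite{KM96}, see {\cite[Conj. 1.10]{KZ}}]\label{conj:KM}
The measure $\nu$ is singular to every Patterson--Sullivan measure for $\Ga$.
\end{conjecture}

In \cite{KZ} the conjecture is phrased for Busemann Patterson--Sullivan measures on the Gardiner--Masur boundary. The restriction of such a measure to $\UE$ satisfies Equation~\eqref{eqn:PS} with $C=1$ \cite{LS,Miy}, so these measures are covered by what follows.

\subsection{Random walks on mapping class groups}

Gadre \cite{Gad} proved that $\nu$ is singular to the Lebesgue measure class, and Gadre--Maher--Tiozzo \cite{GMT} extended this to walks with finite first moment in a word metric. Some condition on the walk is needed: Eskin--Rafi \cite{ER} recently constructed walks with an exponential moment in $\dist_\Tc$ whose stationary measure lies in the Lebesgue class. For general Patterson--Sullivan measures, Kim--Zimmer \cite[Thm. 1.11]{KZ} proved the conjecture when $\Ga$ is relatively hyperbolic and contains a multitwist.

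These proofs of singularity all exploit the distortion of word length in $\Tc$. They give no information about convex cocompact groups, and as far as we know the conjecture was open even for Schottky groups of rank two.

Our main theorem reduces the conjecture to a question in group theory. Following Sageev \cite{Sag}, a subgroup $H$ of a finitely generated group has \emph{codimension one} if the quotient of a Cayley graph by $H$ has more than one end.

\begin{theorem}[see Section~\ref{sec:main} below]\label{thm:main}
Suppose $\Ga<\Mod(\Sigma)$ is non-elementary and $\nu$ is not singular to some coarse Patterson--Sullivan measure for $\Ga$. Then:
\begin{enumerate}
\item $\Ga$ is word hyperbolic and the orbit map $\Ga\to\Tc$ is a quasi-isometric embedding.
\item $\Ga$ has no quasi-convex subgroup of codimension one.
\end{enumerate}
\end{theorem}

The measure $\msf$ need not be symmetric, and nothing is assumed about the dimension or the support of the Patterson--Sullivan measure.

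An infinite word hyperbolic group has a quasi-convex subgroup of codimension one if it is \emph{cubulated}, that is, if it acts properly and cocompactly on a ${\rm CAT}(0)$ cube complex. The same holds if it splits over a quasi-convex subgroup, or if it is a closed hyperbolic $3$-manifold group \cite{Sag,KaMa}. So we obtain the following.

\begin{corollary}\label{cor:main}
Conjecture~\ref{conj:KM} holds in each of the following cases.
\begin{enumerate}
\item $\Ga$ is not word hyperbolic, for instance it contains $\mathbb{Z}^2$ or is not finitely presented.
\item $\Ga$ is virtually a free group, a surface group, or a closed hyperbolic $3$-manifold group.
\item $\Ga$ is cubulated, or splits non-trivially over a virtually cyclic subgroup.
\end{enumerate}
\end{corollary}

\begin{remark}
Theorem~\ref{thm:main} falls short of the full conjecture, because we do not prove that conclusions (1) and (2) are incompatible. We know of no non-elementary subgroup of a mapping class group which satisfies both. An infinite convex cocompact subgroup with property (T), if there is one, would be an example.
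\end{remark}

\subsection{Random walks on discrete subgroups of Lie groups}

The analogous conjecture for discrete subgroups of Lie groups and the Lebesgue class goes back to Kaimanovich--Le Prince \cite{KLP}. B\'enard \cite{Benard} and Kosenko--Tiozzo \cite{KT} recently proved it for Fuchsian groups. Bogachev \cite{Bog} then proved it for cocompact real hyperbolic lattices with a quasi-convex subgroup of codimension one. Kim--Zimmer \cite[Conj. 1.14]{KZ} conjectured more generally that the stationary measure on the Furstenberg boundary is singular to all coarse Iwasawa Patterson--Sullivan measures (see Section~\ref{sec:Lie}). We prove the following case, which allows arbitrary rank.

\begin{theorem}[see Section~\ref{sec:Lie} below]\label{thm:Lie}
Let $\Gsf$ be a connected $\R$-split semisimple Lie group with finite center. Suppose $\Ga<\Gsf$ is Zariski dense, discrete, and word hyperbolic, and has a quasi-convex subgroup of codimension one. Then the $\msf$-stationary measure on the Furstenberg boundary is singular to every coarse Iwasawa Patterson--Sullivan measure for $\Ga$.
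\end{theorem}

This applies to all Zariski dense discrete free and surface subgroups of $\mathsf{SL}(d,\R)$, including the Hitchin ones. The group is not assumed to be Anosov.

\subsection{Na\"im kernels}

Both theorems use a general fact about random walks on word hyperbolic groups. If $G$ is the Green function of the walk, the \emph{Na\"im kernel} of distinct points $\xi,\eta$ in the Gromov boundary $\bd$ is
$$
\Theta(\xi,\eta)=\lim_{x\to\xi,\ y\to\eta}\frac{G(x,y)}{G(x,e)G(e,y)}.
$$
Let $g\in\Ga$ have infinite order, with attracting and repelling points $g^\pm\in\bd$, and let $O\subset\bd\smallsetminus\{g^-\}$ be a compact neighborhood of $g^+$. For a neighborhood $U$ of $g^-$, let $\Ac_U\subset C(O)$ be the closed linear span of the functions
$$
\Theta(\xi,\cdot)/\Theta(g^-,\cdot),\qquad \xi\in U\smallsetminus O.
$$

\begin{theorem}[see Section~\ref{sec:wall} below]\label{thm:wall}
Suppose $\Ga$ is a non-elementary word hyperbolic group with a quasi-convex subgroup of codimension one. If $p:O\to\R$ satisfies $p^j\in\Ac_U$ for all $j\ge0$ and all $U$, then $p$ is constant on a non-empty open subset of $\bd$.
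\end{theorem}

\begin{remark}
Two ideas in the proof of Theorem~\ref{thm:wall} are borrowed. Factoring the Na\"im kernel through a wall is due to Kosenko--Tiozzo \cite{KT}, and measuring the wall by von Neumann dimension is due to Bogachev \cite{Bog}. Those papers conclude using the explicit Liouville kernel on the sphere. Theorem~\ref{thm:wall} asks only for the powers of one real function, which lets us work on fractal limit sets.
\end{remark}

\subsection{Outline of the proof of Theorem~\ref{thm:main}}

In Section~\ref{sec:green} we show that non-singularity forces $G(e,x)\asymp e^{-\delta\dist_\Tc(o,xo)}$. For relatively hyperbolic $\Ga$ this is \cite[Thm. 1.12]{KZ}, and results of this type go back to \cite{BHM}.

In Section~\ref{sec:hyp} we deduce that $\Ga$ is word hyperbolic. Pairwise disjoint laminations lie in a simplicial cone. We use this to show that every point of the Martin boundary is minimal, and then that the asymptotic cones of $\Ga$ are trees.

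The Na\"im kernel is then essentially $i(\xi,\eta)^{-\delta}$, where $i$ is the intersection number. In Section~\ref{sec:linear} we write $i$ on part of the limit set as a matrix coefficient of a semisimple group. We cannot identify this group. However, convexity of $i$ in train track coordinates forces the matrix coefficient to change sign on it. This yields a real root of multiplicity one, and with it the function $p$ in Theorem~\ref{thm:wall}. Zariski closures of train track semigroups were used earlier by Gekhtman--Ma \cite{GM}, and a related non-degeneracy result is the non-arithmeticity theorem of Choi--Kim \cite{CK}.

\section{Preliminaries}

\subsection{Notation}
We write $A\lesssim B$ if $A\le CB$ for a constant $C$ independent of the variables, and $A\asymp B$ if also $B\lesssim A$. The identity of $\Ga$ is $e$, a word metric is $\dist_w$, and $\abs{x}=\dist_w(e,x)$. If $v$ is a linear functional, $\ip{v,w}$ is its value at $w$ and $vA$ is its composition with a linear map $A$.

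\subsection{Random walks}
Let $\Ga$ be non-amenable and put $P(x,y)=\msf(x^{-1}y)$. A \emph{path} is a sequence $(x_n)$ with $P(x_n,x_{n+1})>0$, and the \emph{weight} of a finite path is the product of these numbers. The \emph{Green function} $G(x,y)$ is the total weight of the paths from $x$ to $y$. We abbreviate $G(x)=G(e,x)$.

By Kesten's theorem $\frac12(I+P)$ has norm less than one on $\ell^2(\Ga)$. So $G=(I-P)^{-1}$ is a bounded operator on $\ell^2(\Ga)$, and $G(x)$ decays exponentially in $\abs{x}$. The walk visits $x$ with probability $G(x)/G(e)\le G(x)$. Hence
\begin{equation}\label{eqn:super}
G(x,y)G(y,z)\le G(e)G(x,z)\quad\text{and}\quad G(x)\,x_*\nu\le G(e)\,\nu
\end{equation}
for any stationary measure $\nu$. In particular, $G(x,y)$ changes by a bounded factor when $x$ or $y$ moves a bounded distance.

The \emph{Martin kernel} is $K(x,y)=G(x,y)/G(y)$. The \emph{Martin boundary} $\partial_M\Ga$ is the set of pointwise limits of $K(\cdot,y)$ as $y\to\infty$, and $\Ga\sqcup\partial_M\Ga$ is compact and metrizable. Each $u\in\partial_M\Ga$ is a positive harmonic function with $u(e)=1$. It is \emph{minimal} if every positive harmonic function $u'\lesssim u$ is a multiple of $u$. Let $\mathbb{P}^u$ be the probability measure on infinite paths starting at $e$ which gives an initial segment $(x_0,\dots,x_n)$ its weight times $u(x_n)$. Then $\mathbb{P}^u$-a.e.\ path converges to a minimal point of $\partial_M\Ga$ \cite[Ch. 7]{Woe}.

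\subsection{Word hyperbolic groups}
Suppose $\Ga$ is non-elementary word hyperbolic. Ancona \cite{Anc} (see also \cite{Gou}) proved that $\partial_M\Ga=\bd$, and that for each $R$
\begin{equation}\label{eqn:Ancona}
G(x,y)\lesssim G(x,e)G(e,y)\quad\text{whenever the Gromov product }(x|y)_e\le R.
\end{equation}
We write $K(\cdot,\eta)$ for the function corresponding to $\eta\in\bd$. It satisfies
\begin{equation}\label{eqn:cocycle}
K(x^{-1}y,\eta)=K(y,x\eta)K(x^{-1},\eta).
\end{equation}
The same results hold for the reflected walk, so $\check K(x,\xi)=\lim_{a\to\xi}G(a,x)/G(a,e)$ exists. The Na\"im kernel exists and is continuous off the diagonal \cite[Sect. 6]{CT}. By Equation~\eqref{eqn:super}, $\Theta\ge1/G(e)$.

\subsection{Currents and laminations}\label{sec:currents}
We refer to \cite{Bon,FLP,Iva,MP} for the facts in this subsection. The intersection number $i$ is a continuous symmetric bilinear function on the cone of geodesic currents, and the space $\ML$ of measured laminations is $\{\zeta:i(\zeta,\zeta)=0\}$.

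Fix a current $c$ which is the sum of two simple closed curves that fill $\Sigma$, and put $\norm{\zeta}=i(c,\zeta)$. The currents of norm one form a compact set, and we identify $\PMF$ with the laminations of norm one. For $x\in\Mod(\Sigma)$ we write $x\zeta$ for the linear action and $x\cdot\zeta=x\zeta/\norm{x\zeta}$ for the projective one. Put
$$
\norm{x}=\norm{xc}=\norm{x^{-1}}\quad\text{and}\quad \bar x=xc/\norm{x}.
$$
Then
\begin{equation}\label{eqn:norms}
\norm{x^{-1}\zeta}=\norm{x}\,i(\bar x,\zeta)\lesssim\norm{x}\norm{\zeta}\quad\text{and}\quad \norm{x^{-1}y}=\norm{x}\norm{y}\,i(\bar x,\bar y)\lesssim\norm{x}\norm{y}.
\end{equation}
By compactness $\norm{\lambda}\asymp\Ext_o(\lambda)^{1/2}$ on $\ML$. So Kerckhoff's formula \cite{Ker} gives
\begin{equation}\label{eqn:Ker}
e^{\dist_\Tc(o,xo)}\asymp\sup_{\lambda\in\PMF}\norm{x\lambda}\asymp\norm{x},
\end{equation}
and Equation~\eqref{eqn:PS} becomes
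\begin{equation}\label{eqn:PS2}
\mu(x\cdot A)\asymp\int_A\norm{x\lambda}^{-\delta}\,d\mu(\lambda).
\end{equation}

A family of measured laminations with pairwise zero intersection is supported on a single geodesic lamination. A geodesic lamination has finitely many ergodic transverse measures up to scale. So \emph{such a family lies in a finite dimensional simplicial cone of currents}.

A pseudo-Anosov element $g$ has a stretch factor $\chi>1$ and fixed points $\lambda_g^\pm\in\PMF$ with $g\lambda_g^\pm=\chi^{\pm1}\lambda_g^\pm$. Only multiples of $\lambda_g^\pm$ have zero intersection with $\lambda_g^\pm$ in $\ML$. The action of $g$ on $\PMF$ has uniform north--south dynamics, and
\begin{equation}\label{eqn:pA}
\lim_{n\to\infty}\chi^{-n}g^n\lambda=\frac{i(\lambda_g^-,\lambda)}{i(\lambda_g^-,\lambda_g^+)}\,\lambda_g^+\quad\text{for all }\lambda\in\ML.
\end{equation}

Now let $\Ga<\Mod(\Sigma)$ be non-elementary. Its \emph{limit set} $\La\subset\PMF$ is the unique minimal closed invariant set. It is perfect, and the pairs $(\lambda_g^-,\lambda_g^+)$ with $g\in\Ga$ pseudo-Anosov are dense in $\La\times\La$. Since $i(\bar x,\bar x)=\norm{e}/\norm{x}^2$, the set
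$$
Y=\{\bar x:x\in\Ga\}\cup\PMF
$$
is compact.

For almost every sample path $(x_n)$, the points $x_no$ converge to some $\lambda\in\UE$ with law $\nu$ \cite{KM96}. Then also $\bar x_n\to\lambda$. Indeed, the Liouville current of $x_no$ converges projectively to $\lambda$ and has constant intersection with $x_nc$, so every limit point of $\bar x_n$ has zero intersection with $\lambda$.

\subsection{Train tracks}
Train tracks are assumed birecurrent. There are countably many up to isotopy. The convex cone $\Wc(\tau)$ of non-negative weights on a track $\tau$ is identified with the closed subset of $\ML$ carried by $\tau$. We use three facts.
\begin{enumerate}[label=(T\arabic*)]
\item\label{T1} A lamination carried by $\tau$ and $\tau'$ is carried by a track $\tau''$ which both of them carry. The inclusions of $\Wc(\tau'')$ in $\Wc(\tau)$ and $\Wc(\tau')$ are linear \cite[Ch. 2]{PH}.
\item\label{T2} Two laminations which together fill $\Sigma$ are carried by tracks $\sigma,\tau$ which hit efficiently, and then $i$ is bilinear on $\Wc(\sigma)\times\Wc(\tau)$. One can take thin neighborhoods of the two supports; see \cite[Sect. 3.4]{PH}.
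\item\label{T3} For $\zeta\in\ML$, the function $i(\zeta,\cdot)$ is convex on $\Wc(\tau)$ \cite[App. A]{Mir}.
\end{enumerate}
The reason for \ref{T3} is that the sum of two multicurves carried by $\tau$ is obtained by putting them in minimal position and smoothing the crossings. This creates no new intersections with a third curve.

\part{Na\"im kernels of word hyperbolic groups}

\section{An obstruction from subgroups of codimension one}\label{sec:wall}

In this section we prove Theorem~\ref{thm:wall}. Let $H<\Ga$ be quasi-convex of codimension one, with limit set $\La_H\subset\bd$.

\subsection{Factoring through a wall}
By definition there is an $H$-invariant set $A\subset\Ga$ such that every edge of the Cayley graph leaving $A$ is at bounded distance from $H$, while both $A$ and $\Ga\smallsetminus A$ contain points arbitrarily far from $H$.

A geodesic between two points near $\xi\in\bd\smallsetminus\La_H$ stays far from $H$. So the elements of $\Ga$ near $\xi$ are all in $A$ or all outside $A$. This splits $\bd\smallsetminus\La_H$ into two $H$-invariant open sets, $\Omega^+$ and $\Omega^-$ respectively. Both are non-empty. Indeed, take $x_n$ on one side with $\dist_w(x_n,H)=\abs{x_n}\to\infty$. By quasi-convexity $(x_n|h)_e$ is bounded for $h\in H$, so $x_n$ accumulates outside $\La_H$.

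We may replace $A$ by a translate and $H$ by the corresponding conjugate. Using minimality of $\bd$ and then a large power of $g$, we arrange that
$$
g^-\in\Omega^-\quad\text{and}\quad\Omega^+\subset O.
$$
The $H$-invariant kernel
$$
T(x,y)=P(x,y)\big(\mathbf{1}_A(y)-\mathbf{1}_A(x)\big)
$$
is supported in $W\times W$, where $W$ is a union of finitely many cosets $Hb_1,\dots,Hb_r$. Here we use that $\msf$ has finite support.

\begin{lemma}\label{lem:flux}
For $x\in W$ we have $\check K(x,\xi)\lesssim G(e,x)$ and $K(x,\eta)\lesssim G(x,e)$, uniformly for $\xi,\eta$ in a compact subset of $\bd\smallsetminus\La_H$. Moreover, if $\xi\in\Omega^-$ and $\eta\in\Omega^+$, then
$$
\Theta(\xi,\eta)=\sum_{x,y\in W}\check K(x,\xi)T(x,y)K(y,\eta).
$$
\end{lemma}

\begin{proof}
The set $W$ accumulates only on $\La_H$. So Equation~\eqref{eqn:Ancona} gives $G(a,x)/G(a,e)\lesssim G(e,x)$ and $K(x,b)\lesssim G(x,e)$ for $x\in W$ and $a,b$ near the compact set. This proves the first claim.

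As operators, $T=P\mathbf{1}_A-\mathbf{1}_AP$ and hence $GTG=G\mathbf{1}_A-\mathbf{1}_AG$. So for $a\notin A$ and $b\in A$,
$$
G(a,b)=\sum_{x,y\in W}G(a,x)T(x,y)G(y,b).
$$
Divide by $G(a,e)G(e,b)$ and let $a\to\xi$, $b\to\eta$. Dominated convergence applies because $(GPG)(e,e)<\infty$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:wall}}
Suppose $p$ is not constant on any open set. Fix a compact set $O_0\subset\Omega^+$ with non-empty interior. Then $p$ takes infinitely many values on $O_0$. Given $n$, choose $\eta_1,\dots,\eta_n\in O_0$ at which $p$ takes distinct values.

Define $\Psi:\ell^2(W)\to\ell^2(H\times\{1,\dots,n\})$ by
$$
(\Psi f)(h,j)=\sum_{x,y\in W}f(x)T(x,y)K(h^{-1}y,\eta_j).
$$
By Lemma~\ref{lem:flux}, $\abs{(\Psi f)(h,j)}\lesssim\sum_x\abs{f(x)}(PG)(x,h)$. Hence $\norm{\Psi}^2\lesssim n$, with a constant independent of $n$. Also $\Psi$ commutes with left translation by $H$.

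Let $\Ec$ be the closure of the image of $\Psi$ and let $\Pi$ be the orthogonal projection onto $\Ec$. Since $\ell^2(W)\cong\ell^2(H)^r$, the von Neumann dimension of $\Ec$ is at most $r$ \cite[Thm. 1.12]{Luck}. That is,
\begin{equation}\label{eqn:trace}
\sum_{j=1}^n\norm{\Pi\mathbf{1}_{(e,j)}}^2\le r.
\end{equation}

For $\xi\in\Omega^-$ let $F_\xi=\Psi(\check K(\cdot,\xi)|_W)\in\Ec$. Lemma~\ref{lem:flux} and Equation~\eqref{eqn:cocycle} give
$$
F_\xi(h,j)=K(h^{-1},\eta_j)\,\Theta(\xi,h\eta_j).
$$
Put $F=F_{g^-}$. Then $\norm{F}^2\lesssim n$ and $F(e,j)\ge1/G(e)$.

Consider the bounded functions $q$ on $O$ for which the vector $F(h,j)q(h\eta_j)$ lies in $\Ec$. They form a vector space which is closed under bounded pointwise limits. By the formula for $F_\xi$, this space contains $\Ac_{\Omega^-}$, and hence all polynomials in $p$. Since $p$ is real valued, it contains all continuous functions of $p$, and then the indicator function of each level set of $p$.

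Let $F_j\in\Ec$ be the vector given by the level set through $\eta_j$. The $F_j$ have disjoint supports, so $\sum_j\norm{F_j}^2\le\norm{F}^2$. Further, $F_j(e,j)=F(e,j)$. By the Cauchy--Schwarz inequality,
$$
\sum_{j=1}^n\norm{\Pi\mathbf{1}_{(e,j)}}^2\ge\sum_{j=1}^n\frac{F_j(e,j)^2}{\norm{F_j}^2}\ge\frac{n^2}{G(e)^2\norm{F}^2}\gtrsim n.
$$
For large $n$ this contradicts Equation~\eqref{eqn:trace}. \qed

\section{Three lemmas for applying the obstruction}

In this section we collect the tools used to verify the hypothesis of Theorem~\ref{thm:wall}. The first turns a coarse formula for the Martin kernel into an exact one, by the argument of Gottschalk--Hedlund \cite{GH}.

\begin{lemma}\label{lem:GH}
Let $\Ga$ be non-elementary word hyperbolic and let $g\in\Ga$ have infinite order. Let $Z$ be a compact metrizable $\Ga$-space, let $z_0\in Z$, and let $J:\Ga\times Z\to(0,\infty)$ be continuous with $J(xy,z)=J(x,yz)J(y,z)$. Suppose
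\begin{itemize}
\item every orbit closure in $\bd\times Z$ contains $(g^+,z_0)$, and
\item $K(x,g^+)\asymp J(x^{-1},z_0)$ for $x\in\Ga$.
\end{itemize}
Then the orbit closure $M$ of $(g^+,z_0)$ is minimal, and there is a continuous function $h:M\to(0,\infty)$ with
\begin{equation}\label{eqn:GH}
K(x,\eta)=J(x^{-1},z)\,\frac{h(x^{-1}\eta,x^{-1}z)}{h(\eta,z)}\quad\text{for all }x\in\Ga,\ (\eta,z)\in M.
\end{equation}
\end{lemma}

\begin{proof}
Minimality is immediate. By Equation~\eqref{eqn:cocycle}, $b(x,(\eta,z))=\log K(x^{-1},\eta)-\log J(x,z)$ is a continuous cocycle. So $\Ga$ acts on $M\times\R$ by $x(m,t)=(xm,t+b(x,m))$.

The orbit of $((g^+,z_0),0)$ is bounded, so its closure contains a compact minimal set $C$, which projects onto $M$. If $C$ contains $(m,t)$ and $(m,t+s)$, then $C$ is invariant under translation by $s$, and so $s=0$. Thus $C$ is the graph of a continuous function, which we take to be $\log h$.
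\end{proof}

We use the lemma as follows. Suppose $a\in\Ga$ and $(\eta,z),(\eta',z')\in M$, where $\eta,\eta'\ne a^{-1}g^-$ and both $g^naz$ and $g^naz'$ converge to $z_0$. Taking $x=a^{-1}g^{-n}$ in Equation~\eqref{eqn:GH} gives
\begin{equation}\label{eqn:ratio}
\frac{\Theta(a^{-1}g^-,\eta)}{\Theta(a^{-1}g^-,\eta')}=\frac{h(\eta',z')}{h(\eta,z)}\lim_{n\to\infty}\frac{J(g^na,z)}{J(g^na,z')}.
\end{equation}

The second lemma lets us pass from a limit set to its Zariski closure.

\begin{lemma}\label{lem:analytic}
Let $T\in\mathsf{GL}(d,\R)$ have spectral radius less than one and let $B\subset\R^d$. Let $f$ be a real analytic map from a neighborhood of $0$ to a Banach space. Suppose that for each $y\in B$ we have $f(T^ny)=0$ for all large $n$. Then $f$ vanishes near $0$ on the Zariski closure of $B$.
\end{lemma}

\begin{proof}
Write $T=T_1T_0$ with commuting factors, where $T_1$ is diagonalizable with eigenvalues in $(0,1)$ and the eigenvalues of $T_0$ have modulus one. Group the Taylor series as $f=\sum_tf_t$, where $t$ runs over a closed discrete subset of $[0,\infty)$ and $f_t$ is a polynomial with $f_t\circ T_1=e^{-t}f_t$.

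Fix $y\in B$ and put $q_t(n)=f_t(T_0^ny)$. Then $\sum_te^{-tn}q_t(n)=0$ for large $n$. Suppose some $q_t$ is not identically zero, and take the least such $t$. Since $T_0^ny$ grows at most polynomially, the later terms sum to $o(e^{-tn})$. So $q_t(n)\to0$. But $q_t$ is a finite combination of functions $n^k\omega^n$ with $\abs{\omega}=1$, and such a combination tends to zero only if it is zero.

Hence every $f_t$ vanishes on $B$, and so on its Zariski closure.
\end{proof}

The third lemma produces the function $p$. Let $\Lsf$ be a connected semisimple Lie group with finite center and Lie algebra $\lf$. Let $\Msf\Asf\Nsf$ be a minimal parabolic subgroup, $\Nsf^-$ the opposite unipotent group, and $\lf_\alpha$ the restricted root spaces. Call a simple root $\alpha$ \emph{real} if $\dim(\lf_\alpha\oplus\lf_{2\alpha})=1$.

\begin{lemma}\label{lem:root}
Let $E$ be a finite dimensional real representation of $\Lsf$. Suppose $w_0\in E$ is fixed by $\Nsf$ and spans an $\Msf\Asf$-invariant line, $v_0\in E^*$ is fixed by $\Nsf^-$, and $\ip{v_0,w_0}\ne0$. Let $\alpha$ be a real simple root with $\lf_{-\alpha}w_0\neq0$, and let $X\in\lf_\alpha$ be non-zero. Then $v_0X\notin\R v_0$, and there is an integer $k\ge1$ such that
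\begin{equation}\label{eqn:root}
\frac{\ip{v_0e^{tX},w}}{\ip{v_0,w}}=(1+t\,p(w))^k,\quad\text{where}\quad p(w)=\frac{\ip{v_0X,w}}{k\ip{v_0,w}},
\end{equation}
for all $t \in \R$ and all $w\in\overline{\R\Lsf w_0}$ with $\ip{v_0,w}\ne0$.
\end{lemma}

\begin{proof}
Complete $X$ to an $\mathfrak{sl}_2$-triple with $X^-\in\lf_{-\alpha}$. Then $w_0$ is a highest weight vector for this triple, of some weight $k\ge1$. We have $\Nsf^-=\Nsf'\exp(\R X^-)$, where $\Nsf'$ corresponds to the other negative roots and is normalized by $e^{tX}$. For $w=n'e^{yX^-}w_0$ with $n'\in\Nsf'$,
$$
\ip{v_0,e^{tX}w}=\ip{v_0,e^{tX}e^{yX^-}w_0}=(1+ty)^k\ip{v_0,w_0}.
$$
So $p(w)=y$ and Equation~\eqref{eqn:root} holds on $\Nsf^-w_0$. In particular $p$ is not constant, which means $v_0X\notin\R v_0$. The general case follows by homogeneity and the density of $\Nsf^-\Msf\Asf\Nsf$ in $\Lsf$.
\end{proof}

\part{Mapping class groups and Lie groups}

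\section{The Green function}\label{sec:green}

In this section $\Ga<\Mod(\Sigma)$ is non-elementary, and $\mu$ is a coarse Patterson--Sullivan measure of dimension $\delta$ which is not singular to $\nu$.

\begin{theorem}\label{thm:green}
We have $\delta>0$, $\#\{x\in\Ga:\norm{x}\le r\}\lesssim r^\delta$, and $G(x)\asymp\norm{x}^{-\delta}$.
\end{theorem}

The measure $\nu$ is quasi-invariant, and it is ergodic because it is the only stationary measure. So the part of $\mu$ which is absolutely continuous with respect to $\nu$ satisfies Equation~\eqref{eqn:PS} and is equivalent to $\nu$. We may therefore assume that $\mu$ and $\nu$ are equivalent.

\subsection{Good elements}
The two lemmas below are versions of the extension and shadow lemmas for groups with a contracting element, cf.\ \cite{Cou,Yang}.

Fix a pseudo-Anosov element of $\Ga$ with fixed points $\lambda^\pm$. The function $i(\lambda^\pm,\cdot)$ is positive on $Y\smallsetminus\{\lambda^\pm\}$. Also $i(\bar z,\overline{zs})\to0$ as $z\to\infty$, for each $s\in\Ga$. By compactness we can choose, in turn, open neighborhoods $W^\pm\supset U^\pm\supset U_0^\pm$ of $\lambda^\pm$ in $Y$ such that:
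\begin{enumerate}[label=(N\arabic*)]
\item\label{N1} $W^-\cap W^+=\emptyset$, and there are no $z,z'$ with $P(z,z')>0$, $\bar z\in W^-$, and $\bar z'\in W^+$.
\item\label{N2} $i$ is bounded below by a positive constant on $U^\pm\times(Y\smallsetminus W^\pm)$.
\item\label{N3} $i$ is positive on $U_0^\pm\times(Y\smallsetminus U^\pm)$.
\end{enumerate}

\begin{definition}
An element $x\in\Ga$ is \emph{good} if $x\cdot(U^+\cup\{\bar e\})\subset U^+$ and $x^{-1}\cdot(U^-\cup\{\bar e\})\subset U^-$.
\end{definition}

Products of good elements are good. By Equation~\eqref{eqn:norms} and \ref{N2},
\begin{equation}\label{eqn:good}
\norm{x\zeta}\asymp\norm{x}\quad\text{if $x$ is good and }\zeta\in Y\smallsetminus W^-.
\end{equation}
In particular, $\norm{xy}\asymp\norm{x}\norm{y}$ if $x$ is good and $\bar y\in U^+$.

\begin{lemma}\label{lem:good}
There is a finite set $F\subset\Ga$ such that $FxF$ contains a good element for all but finitely many $x\in\Ga$.
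\end{lemma}

\begin{proof}
Choose $F=F^{-1}$ finite so that each point of $\PMF$ has an $F$-translate in $U_0^+$ and one in $U_0^-$. Suppose the lemma fails along a sequence $x_n\to\infty$. We may assume $\bar x_n\to\zeta^+$ and $\overline{x_n^{-1}}\to\zeta^-$. Pick $s,t\in F$ with $s\cdot\zeta^+\in U_0^+$ and $t\cdot\zeta^-\in U_0^-$, and let $y_n=sx_nt^{-1}$.

Let $\zeta_n\in U^+\cup\{\bar e\}$. For large $n$, \ref{N2} gives
$$
\norm{y_n\zeta_n}\asymp i(tx_n^{-1}c,\zeta_n)\gtrsim\norm{x_n}.
$$
On the other hand $i(sx_nc,y_n\zeta_n)=\norm{t^{-1}\zeta_n}$ is bounded. So every limit point of $y_n\cdot\zeta_n$ has zero intersection with $s\cdot\zeta^+$, and lies in the open set $U^+$ by \ref{N3}. Hence $y_n\cdot(U^+\cup\{\bar e\})\subset U^+$ for large $n$. The same argument applies to $y_n^{-1}$ and $U^-$. So $y_n$ is good for large $n$, which is a contradiction.
\end{proof}

\begin{lemma}\label{lem:count}
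We have $\delta>0$ and $\#\{x:\norm{x}\le r\}\lesssim r^\delta$.
\end{lemma}

\begin{proof}
Suppose $x,y$ are good with norms in $[r,2r]$, and $\zeta\in x\cdot U^+\cap y\cdot U^+$. We claim that $z=x^{-1}y$ has bounded norm. If $\bar z\notin W^-$, then $\norm{y}\asymp\norm{x}\norm{z}$ by Equation~\eqref{eqn:good}. Otherwise $\bar z\notin W^+$, and \ref{N2} together with Equation~\eqref{eqn:good} gives
$$
\norm{z}\asymp\norm{z^{-1}(x^{-1}\cdot\zeta)}=\frac{\norm{y^{-1}\zeta}}{\norm{x^{-1}\zeta}}\asymp\frac{\norm{x}}{\norm{y}}.
$$
This proves the claim.

So these sets $x\cdot U^+$ have bounded overlap. Since $\La\subset\operatorname{supp}\mu$, Equations~\eqref{eqn:PS2} and~\eqref{eqn:good} show that each has measure $\asymp r^{-\delta}$. With Lemma~\ref{lem:good}, we get $\#\{x:r\le\norm{x}\le2r\}\lesssim r^\delta$. The group $\Ga$ has exponential growth and $\log\norm{x}\lesssim\abs{x}+1$, so $\delta>0$. Summing over dyadic scales finishes the proof.
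\end{proof}

\subsection{Typical elements}

\begin{lemma}\label{lem:typical}
There are a Borel set $B\subset\PMF$ and good elements $a_n$ such that $d\nu/d\mu\asymp1$ a.e.\ on $B$, $\mu(B\cap U^+)>0$,
$$
G(a_n)\gtrsim\norm{a_n}^{-\delta},\quad\text{and}\quad\nu(a_n^{-1}\cdot B)\to1.
$$
\end{lemma}

\begin{proof}
There is $C$ such that, for every large $r$, almost every sample path $(x_n)$ visits the shell $\{r\le\norm{x}\le Cr\}$. By Lemma~\ref{lem:count}, it visits a point of this shell with $G(x)<\epsilon\norm{x}^{-\delta}$ with probability $\lesssim\epsilon$. Fix $\epsilon$ so that this probability is at most $1/2$. Then, with probability at least $1/2$, we have $G(x_n)\ge\epsilon\norm{x_n}^{-\delta}$ for infinitely many $n$.

Choose $B_0$ with $\nu(B_0)>1/2$ on which $d\nu/d\mu\asymp1$. The number $\nu(x_n^{-1}\cdot B_0)$ is the probability, given the first $n$ steps, that the limit of the path lies in $B_0$. By martingale convergence it tends to $1$ with probability $\nu(B_0)$. So some sample path has both properties.

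Pass to a subsequence along which $G(x_n)\ge\epsilon\norm{x_n}^{-\delta}$ and $a_n=sx_nt$ is good for fixed $s,t\in F$. Each element of $\Ga$ has bounded Radon--Nikodym derivatives for both $\mu$ and $\nu$. So we can take $B$ to be the union of $s\cdot B_0$ and a positive measure subset of $U^+$ on which $d\nu/d\mu\asymp1$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:green}}
By Lemma~\ref{lem:good} it suffices to estimate $G(x)$ for good $x$ of large norm. No constant below depends on $x$.

Since $x_*\mu\ll\nu$, we can choose $a=a_n$ so that
$$
A=\{\lambda\in B\cap U^+:ax\cdot\lambda\in B\}
$$
has at least half the $\mu$-measure of $B\cap U^+$. Put $b=ax$. Then $b$ is good, $\norm{b}\asymp\norm{a}\norm{x}$, and
\begin{equation}\label{eqn:A}
\nu(A)\asymp1,\qquad\nu(b\cdot A)\asymp\mu(b\cdot A)\asymp\norm{b}^{-\delta}.
\end{equation}

\emph{The upper bound.} By Equation~\eqref{eqn:super},
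$$
G(a)G(x)\lesssim G(b)\lesssim\nu(b\cdot A)/\nu(A)\lesssim\norm{a}^{-\delta}\norm{x}^{-\delta}.
$$
So $G(x)\lesssim\norm{x}^{-\delta}$. From now on we use this for all elements of $\Ga$.

\emph{The lower bound.} If a sample path $(x_n)$ converges to a point of $b\cdot A$, then $\overline{b^{-1}x_n}\in U^+$ for large $n$. So if $r$ is large enough, then with probability $\gtrsim\norm{b}^{-\delta}$ the walk visits a point $by$ with $\bar y\in U^+$ and $\norm{y}\asymp r$. By Lemma~\ref{lem:count}, one such $y$ satisfies
\begin{equation}\label{eqn:lower}
G(by)\gtrsim\norm{b}^{-\delta}\norm{y}^{-\delta}.
\end{equation}

Let $t\in\{a,b\}$. Then $\overline{t^{-1}}\in U^-$ and $\overline{t^{-1}by}\in U^+$. By \ref{N1}, every path from $e$ to $by$ passes through a point $tz$ with $\bar z\notin W^-\cup W^+$. By \ref{N2} and the upper bound, the paths through such a point have total weight at most
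$$
G(t^{-1},z)\,G(z,t^{-1}by)\lesssim\big(\norm{t}\norm{z}^2\norm{t^{-1}by}\big)^{-\delta}\asymp\norm{b}^{-\delta}\norm{y}^{-\delta}\norm{z}^{-2\delta}.
$$
The series $\sum_z\norm{z}^{-2\delta}$ converges. So there is a finite set $D$, independent of $x$, such that the paths meeting both $aD$ and $bD$ carry at least half of $G(by)$. These two sets can be met in either order, so
\begin{align*}
G(by)&\lesssim G(a)G(x)G(y)+G(b)G(x^{-1})G(xy)\\
&\lesssim\norm{a}^{-\delta}\norm{y}^{-\delta}\big(G(x)+\norm{x}^{-3\delta}\big).
\end{align*}
With Equation~\eqref{eqn:lower} this gives $\norm{x}^{-\delta}\lesssim G(x)+\norm{x}^{-3\delta}$. Hence $G(x)\gtrsim\norm{x}^{-\delta}$ when $\norm{x}$ is large. \qed

\section{Word hyperbolicity}\label{sec:hyp}

In this section we keep the hypotheses of Section~\ref{sec:green} and prove the first part of Theorem~\ref{thm:main}.

\begin{theorem}\label{thm:hyp}
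The group $\Ga$ is word hyperbolic and the orbit map $\Ga\to\Tc$ is a quasi-isometric embedding.
\end{theorem}

The second assertion follows from Theorem~\ref{thm:green}, Equation~\eqref{eqn:Ker}, and the exponential decay of $G$. Explicitly, there is $L\ge1$ with
\begin{equation}\label{eqn:QI}
L^{-1}\abs{x}-L\le\log\norm{x}\le L\abs{x}+L.
\end{equation}

\subsection{The Martin boundary}
By Theorem~\ref{thm:green},
\begin{equation}\label{eqn:K}
K(x,y)\asymp i(xc,\bar y)^{-\delta}.
\end{equation}
So if $y_n\to u\in\partial_M\Ga$ and $\bar y_n\to\lambda$, then $u(x)\asymp i(xc,\lambda)^{-\delta}$ with uniform constants.

\begin{lemma}\label{lem:chain}
For $k\ge1$ let $\omega_k$ be a finite sequence in $\Ga$. Suppose consecutive terms are at uniformly bounded distance and
$$
\lim_{k\to\infty}\ \max_{y,y'\in\omega_k}i(\bar y,\bar y')=0.
$$
If the first terms of the $\omega_k$ converge to a minimal point $u\in\partial_M\Ga$, then so do the last terms, and the limit is the same.
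\end{lemma}

\begin{proof}
Taking $y=y'$ shows that $\omega_k$ leaves every finite set. Suppose the lemma fails. After passing to a subsequence, the last terms converge to some $u'\ne u$, and the sets $\{(y,\bar y):y\in\omega_k\}$ converge in the Hausdorff topology to a compact set $C\subset\partial_M\Ga\times\PMF$. The laminations occurring in $C$ have pairwise zero intersection, so they lie in a finite dimensional simplicial cone. Let $C'\subset\partial_M\Ga$ be the projection of $C$.

We claim that $u$ is isolated in $C'$. Suppose $(u_j,\lambda_j)\in C$ and $u_j\to u$. We may assume that $\lambda_j\to\lambda$, and then $(u,\lambda)\in C$. Since the cone is simplicial, it contains $\lambda_j-\frac12\lambda$ for large $j$. Hence
$$
u_j(x)\asymp i(xc,\lambda_j)^{-\delta}\le2^\delta i(xc,\lambda)^{-\delta}\asymp u(x).
$$
By minimality $u_j=u$, which proves the claim.

Choose an open neighborhood $N$ of $u$ in $\Ga\sqcup\partial_M\Ga$ with $\overline N\cap C'=\{u\}$. For large $k$ the sequence $\omega_k$ starts in $N$ and ends outside it. So it has consecutive terms $y_k\in N$ and $y_k'\notin N$. Then $y_k\to u$. As $K(\cdot,y_k')\asymp K(\cdot,y_k)$ and $u$ is minimal, also $y_k'\to u$. This contradicts $y_k'\notin N$.
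\end{proof}

\begin{lemma}\label{lem:minimal}
Every point of $\partial_M\Ga$ is minimal.
\end{lemma}

\begin{proof}
By Theorem~\ref{thm:green} we can fix $\epsilon>0$ with $\epsilon\sum_xG(x)^{3/2}\le1/2$. Call a finite path $(x_n)$ starting at $e$ \emph{regular} if $K(x_m,x_n)>\epsilon G(x_m)^{1/2}$ whenever $m\le n$. By Equation~\eqref{eqn:K}, a regular path satisfies
\begin{equation}\label{eqn:regular}
i(\bar x_m,\bar x_n)\lesssim\norm{x_m}^{-1/2}\quad\text{for }m\le n.
\end{equation}

We first show that, for every $y$, the regular paths to $y$ have total weight at least $G(y)/2$. Fix $x\in\Ga$, and put $t=\epsilon G(x)^{1/2}$ and $Z=\{z:K(x,z)\le t\}$. For $z\in Z$ let $\ell(z)$ be the weight of the paths from $z$ to $y$ which do not return to $Z$. Consider the paths from $e$ to $y$ which visit $x$ and, at that time or later, visit $Z$. Cutting at the first visit to $x$ and the last visit to $Z$ bounds their weight by
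$$
G(x)\sum_{z\in Z}G(x,z)\ell(z)\le t\,G(x)\sum_{z\in Z}G(z)\ell(z)\le\epsilon\,G(x)^{3/2}G(y).
$$
Summing over $x$ proves the assertion.

Now let $y_k\to u\in\partial_M\Ga$. Let $\Omega_n$ be the set of infinite paths whose first $n$ steps extend to a regular path ending at $y_k$ for infinitely many $k$. There are finitely many initial segments of length $n$. The proportion of $G(y_k)$ carried by the paths with a given initial segment converges to the $\mathbb{P}^u$-probability of that segment. So $\mathbb{P}^u(\Omega_n)\ge1/2$. The sets $\Omega_n$ decrease, so their intersection contains a path $(x_n)$ which converges to a minimal point $u_0$.

For each $n$, extend $(x_0,\dots,x_n)$ to a regular path ending at some $y_k$ with $k\ge n$, and let $\omega_n$ be its part from time $n$ on. For $z\in\omega_n$, Equations~\eqref{eqn:norms} and~\eqref{eqn:regular} give
$$
\norm{z}^{-2}\lesssim i(\bar x_n,\bar z)\lesssim\norm{x_n}^{-1/2}.
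$$
So $\min_{z\in\omega_n}\norm{z}\to\infty$. By Equation~\eqref{eqn:regular} again, the $\omega_n$ satisfy the hypothesis of Lemma~\ref{lem:chain}. Thus $u=u_0$.
\end{proof}

\begin{lemma}\label{lem:flat}
There is $\kappa\in(0,1)$ such that for each $s\in\Ga$,
$$
\lim_{\abs{y}\to\infty}\ \max_{\dist_w(y,y')\le\kappa\abs{y}}\abs{\log K(s,y)-\log K(s,y')}=0.
$$
\end{lemma}

\begin{proof}
Suppose $\dist_w(y,y')\le\kappa\abs{y}$ and $z,z'$ lie on a word geodesic from $y$ to $y'$. By Equations~\eqref{eqn:norms} and~\eqref{eqn:QI},
$$
\log i(\bar z,\bar z')\le\big(L\kappa-2L^{-1}(1-\kappa)\big)\abs{y}+3L.
$$
Fix $\kappa$ so that the coefficient of $\abs{y}$ is negative. If $y_k\to u\in\partial_M\Ga$ and $\dist_w(y_k,y_k')\le\kappa\abs{y_k}$, then Lemmas~\ref{lem:chain} and~\ref{lem:minimal} give $y_k'\to u$. The lemma follows by compactness.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:hyp}}
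Put $D(x,y)=-\log G(x,y)$ and
$$
[x,x';y,y']=D(x,y)-D(x',y)-D(x,y')+D(x',y').
$$
This is additive under subdividing either pair. Moreover,
$$
[x,xs;y,y']=\log K(s,x^{-1}y)-\log K(s,x^{-1}y').
$$
Suppose $\dist_w(x,x')$ and $\dist_w(y,y')$ are at most $\frac\kappa2\dist_w(x,y)$. Summing along a word geodesic from $x$ to $x'$ and using Lemma~\ref{lem:flat}, we get
\begin{equation}\label{eqn:sublinear}
[x,x';y,y']=o(\dist_w(x,y))\quad\text{as }\dist_w(x,y)\to\infty.
\end{equation}

Let $\mathcal{C}$ be an asymptotic cone of $(\Ga,\dist_w)$. The difference between $D(x,y)$ and $\delta\dist_\Tc(xo,yo)$ is bounded. So $D$ induces a metric $D_\infty$ on $\mathcal{C}$, which is bi-Lipschitz to the cone metric by Equation~\eqref{eqn:QI}. Define the bracket on $\mathcal{C}$ using $D_\infty$. By Equation~\eqref{eqn:sublinear}, it vanishes when the distances from $x$ to $x'$ and from $y$ to $y'$ are less than $\frac\kappa2$ times the distance from $x$ to $y$. By subdividing, it vanishes whenever some arc from $x$ to $x'$ is disjoint from some arc from $y$ to $y'$.

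Suppose $\mathcal{C}$ contains a simple closed curve, and pick distinct points $x,x'$ on it. Let $y\to x$ and $y'\to x'$ inside one of the two open arcs between them. Then
$$
0=[x,x';y,y']\to-2D_\infty(x,x')\ne0,
$$
which is absurd. So the geodesic space $\mathcal{C}$ is an $\R$-tree. A finitely generated group all of whose asymptotic cones are $\R$-trees is word hyperbolic, by a theorem of Gromov \cite[Ch. 11]{DK}. \qed

\section{The linear structure of the limit set}\label{sec:linear}

In this section $\Ga<\Mod(\Sigma)$ is any non-elementary subgroup, and no random walk is involved.

\begin{theorem}\label{thm:linear}
There exist
\begin{itemize}
\item open sets $U,V\subset\La$ and a pseudo-Anosov $g\in\Ga$, with stretch factor $\chi$, such that $\lambda_g^-\in U$ and $\lambda_g^+\in V$,
\item a finite dimensional real vector space $E$ and continuous maps $v:U\to E^*$ and $w:V\to E$, extended homogeneously to positive multiples,
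\item a semigroup $S\subset\{a\in\Ga:a\cdot V\subset V,\ a^{-1}\cdot U\subset U\}$ containing $g$, a connected semisimple Lie group $\Lsf<\mathsf{SL}(E)$, and a homomorphism $\rho:S\to\R_{>0}\Lsf$,
\end{itemize}
with the following properties, where $v_0=v(\lambda_g^-)$ and $w_0=w(\lambda_g^+)$.
\begin{enumerate}
\item $i(\xi,\eta)=\ip{v(\xi),w(\eta)}>0$ on $U\times V$, and $w(V')$ spans $E$ for every non-empty open $V'\subset V$.
\item $w(a\eta)=\rho(a)w(\eta)$ and $v(a^{-1}\xi)=v(\xi)\rho(a)$ for $a\in S$. Also $\chi^{-n}\rho(g)^n\to w_0\otimes v_0/\ip{v_0,w_0}$.
\item The projection of $\rho(S)$ to $\Lsf$ is Zariski dense.
\item There are $X\in\lf$ and $k\ge1$ such that $Xw_0=0$, $v_0X\notin\R v_0$, and Equation~\eqref{eqn:root} holds on $w(V)$.
\end{enumerate}
\end{theorem}

The main point is part (4), which rests on Lemma~\ref{lem:sign} below.

\subsection{Proof of Theorem~\ref{thm:linear} parts (1)--(3)}
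The filling pairs form a non-empty open subset of $\La\times\La$. By \ref{T2} and the Baire category theorem, there are non-empty open sets $U,V\subset\La$ and tracks $\sigma,\tau$ such that $U\subset\Wc(\sigma)$, $V\subset\Wc(\tau)$, and $i$ is bilinear on $\Wc(\sigma)\times\Wc(\tau)$. We may assume $i>0$ on $\overline U\times\overline V$.

Let $R^-$ and $R^+$ be the linear spans of $U$ and $V$ in the weight spaces of $\sigma$ and $\tau$. Shrink $U$ and $V$ so that the dimensions are as small as possible. Then every non-empty open subset of $U$ spans $R^-$, and likewise for $V$ and $R^+$.

Let $E$ be the quotient of $R^+$ by the annihilator of $R^-$. Let $w:R^+\to E$ be the quotient map and let $v:R^-\to E^*$ be the surjection induced by $i$. This gives (1).

Let $S_1=\{a\in\Ga:a\cdot V\subset V,\ a^{-1}\cdot U\subset U\}$. For $a\in S_1$, $\xi\in U$, and $\eta\in V$,
$$
\ip{v(\xi),w(a\eta)}=i(\xi,a\eta)=\ip{v(a^{-1}\xi),w(\eta)}.
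$$
Since $v(U)$ spans $E^*$, every linear relation among the vectors $w(\eta)$ also holds among the $w(a\eta)$. So $w(\eta)\mapsto w(a\eta)$ extends to a linear map $\rho(a)$. It is invertible because $w(a\cdot V)$ spans $E$, and it satisfies the two identities in (2).

Call a pseudo-Anosov $\gamma\in\Ga$ \emph{adapted} if $(\lambda_\gamma^-,\lambda_\gamma^+)\in U\times V$. These pairs are dense in $U\times V$. If $\gamma$ is adapted, then $\gamma^n\in S_1$ for large $n$, and Equation~\eqref{eqn:pA} gives
\begin{equation}\label{eqn:rankone}
\chi(\gamma)^{-n}\rho(\gamma^n)\to\frac{w(\lambda_\gamma^+)\otimes v(\lambda_\gamma^-)}{i(\lambda_\gamma^-,\lambda_\gamma^+)}.
\end{equation}

Rescale each $\rho(a)$ by a positive number to have determinant $\pm1$. The Zariski closure of the resulting semigroup is a group with finitely many connected components. Let $\Lsf$ be its identity component, in the usual topology, and let $S=\rho^{-1}(\R_{>0}\Lsf)$. Finitely many translates of $\rho(S)$ cover $\rho(S_1)$, which gives (3). Every element of $S_1$ has a power in $S$. So we can fix an adapted $g\in S$, and (2) follows.

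By Equation~\eqref{eqn:rankone} and density, the linear span of $\Lsf$ contains $w(\eta)\otimes v(\xi)$ for all $(\xi,\eta)\in U\times V$. So it is all of $\operatorname{End}(E)$. Hence $\lf$ acts absolutely irreducibly by traceless matrices, and is therefore semisimple. Equation~\eqref{eqn:rankone} also shows that
\begin{equation}\label{eqn:cones}
w(V)\subset\overline{\R_{>0}\Lsf w_0}\quad\text{and}\quad v(U)\subset\overline{\R_{>0}v_0\Lsf}.
\end{equation}

\subsection{A change of sign}

\begin{lemma}\label{lem:sign}
The function $\Delta(x)=\ip{v_0,xw_0}$ takes a negative value on $\Lsf$.
\end{lemma}

\begin{proof}
Choose a non-empty open set $V_1\subset V$ whose closure misses $\lambda_g^+$. Choose a power $\gamma$ of $g$ with $\gamma^{-1}\cdot V_1\subset U$, and put $V_2=\gamma\cdot V$. Then
$$
V_1\subset\Wc(\gamma\sigma)\cap\Wc(\tau),\qquad V_2\subset\Wc(\gamma\tau)\cap\Wc(\tau),
$$
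and $i$ is bilinear on $\Wc(\gamma\sigma)\times\Wc(\gamma\tau)$. By \ref{T1} and the Baire category theorem, we can shrink each $V_j$ so that it is carried by a single track which is carried by both of the corresponding tracks above.

Let $C_j$ be the convex cone generated by $V_j$ in $\Wc(\tau)$. It has non-empty interior in $R^+$. By the choice of $V_j$, there is a bilinear form $Q$ on $R^+\times R^+$ which equals $i$ on $C_1\times C_2$. Since $i>0$ on $V_1\times V_2$, we have $Q\ne0$.

Fix $\zeta\in C_1$. By \ref{T3}, the function $i(\zeta,\cdot)$ is convex on $\Wc(\tau)\cap R^+$. It agrees with the linear function $Q(\zeta,\cdot)$ on an open subset of $R^+$, so it dominates $Q(\zeta,\cdot)$ on all of $\Wc(\tau)\cap R^+$. Evaluating at $\zeta$ gives
\begin{equation}\label{eqn:negative}
Q(\zeta,\zeta)\le i(\zeta,\zeta)=0\quad\text{for all }\zeta\in C_1.
\end{equation}

For $\zeta\in V_1$ and $\eta\in V_2$ we have $Q(\zeta,\eta)=i(\gamma^{-1}\zeta,\gamma^{-1}\eta)$, that is,
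$$
Q(\zeta,\eta)=\ip{v(\gamma^{-1}\zeta),\rho(\gamma)^{-1}w(\eta)}.
$$
By linearity this formula holds for all $\eta\in R^+$.

Now suppose $\Delta\ge0$ on $\Lsf$. Then the formula and Equation~\eqref{eqn:cones} give $Q\ge0$ on $V_1\times V_1$. Applying Equation~\eqref{eqn:negative} to the sum of two points of $V_1$, we find that $Q=0$ on $V_1\times V_1$. Since $V_1$ spans $R^+$, this contradicts $Q\ne0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:linear} part (4)}
Choose $\Msf\Asf\Nsf<\Lsf$ so that the hyperbolic part of the rescaled $\rho(g)$ lies in the closed positive chamber of $\Asf$. By (2), its top eigenspaces in $E$ and $E^*$ are $\R w_0$ and $\R v_0$. Hence $\Msf\Asf$ preserves $\R w_0$, $\Nsf$ fixes $w_0$, and $\Nsf^-$ fixes $v_0$.

So on each Bruhat cell $\Nsf^-s\Msf\Asf\Nsf$, the function $\Delta$ vanishes either identically or nowhere. Removing a closed union of cells of codimension at least two does not disconnect $\Lsf$. By Lemma~\ref{lem:sign}, $\Delta$ takes both signs, so it vanishes on a cell of codimension one.

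The cells of codimension one correspond to the reflections $s_\alpha$ in the real simple roots. The reflection $s_\alpha$ is represented in the subgroup generated by $\exp\lf_{\pm\alpha}$. As $\Delta(s_\alpha)=0$, this subgroup does not fix $w_0$, and so $\lf_{-\alpha}w_0\ne0$. Now (4) follows from Lemma~\ref{lem:root} and Equation~\eqref{eqn:cones}. \qed

\section{The main theorem}\label{sec:main}

In this section we finish the proof of Theorem~\ref{thm:main}. Part (1) is Theorem~\ref{thm:hyp}. Suppose for a contradiction that $\Ga$ has a quasi-convex subgroup of codimension one. We use the objects in Theorem~\ref{thm:linear} and write $\lambda^\pm=\lambda_g^\pm$.

\subsection{A formula for the Na\"im kernel}
We apply Lemma~\ref{lem:GH} with $Z=\La$, $z_0=\lambda^+$, and $J(x,\lambda)=\norm{x\lambda}^{-\delta}$. The stabilizers of $g^-$ and $\lambda^-$ are virtually cyclic. So each point of $\bd\times\La$ has a translate $(\eta,\lambda)$ with $\eta\ne g^-$ and $\lambda\ne\lambda^-$, and then $g^n(\eta,\lambda)\to(g^+,\lambda^+)$. This is the first hypothesis. The second follows from Equation~\eqref{eqn:K} with $y=g^n$. Let $M$ and $h$ be given by the lemma.

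The only point of $M$ over $g^+$ is $(g^+,\lambda^+)$. Otherwise, applying $g^{-n}$ shows that $(g^+,\lambda^-)\in M$. Equation~\eqref{eqn:GH} at these two fixed points of $g$ would then give $\chi^{-\delta}=K(g^{-1},g^+)=\chi^\delta$, which is false.

So there is a compact neighborhood $O\subset\bd\smallsetminus\{g^-\}$ of $g^+$ such that
$$
M_O=\{(\eta,\lambda)\in M:\eta\in O\}\subset\bd\times V.
$$
Let $a\in S\cup\{e\}$ satisfy $a^{-1}g^-\notin O$, where $\rho(e)$ is the identity. By Equations~\eqref{eqn:ratio} and~\eqref{eqn:pA}, there is $C_a>0$ with
\begin{equation}\label{eqn:Theta}
\Theta(a^{-1}g^-,\eta)=\frac{C_a}{h(\eta,\lambda)}\,\ip{v_0\rho(a),w(\lambda)}^{-\delta}\quad\text{for all }(\eta,\lambda)\in M_O.
\end{equation}

\subsection{Proof of Theorem~\ref{thm:main} part (2)}
Let $E_0^*$ be the annihilator of $w_0$. For small $y\in E_0^*$, define $\Phi(y)\in C(M_O)$ by
$$
\Phi(y)(\eta,\lambda)=\left(1+\frac{\ip{y,w(\lambda)}}{\ip{v_0,w(\lambda)}}\right)^{-\delta}.
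$$
The map $\Phi$ is real analytic. For $a\in S$ put
$$
y_a=\frac{\ip{v_0,w_0}}{\ip{v_0\rho(a),w_0}}\,v_0\rho(a)-v_0\in E_0^*.
$$
By Theorem~\ref{thm:linear}(2), the map $Ty=\chi^{-1}y\rho(g)$ has spectral radius less than one on $E_0^*$, and $y_{ag}=Ty_a$. By Theorem~\ref{thm:linear}(3), the Zariski closure of $\{y_a:a\in S\}$ contains $v_0e^{tX}-v_0$ for all $t$.

If $a\in S$, then $a^{-1}g^-\ne g^+$. Otherwise $a$ would conjugate a positive power of $g$ to a negative one, and so $a\cdot\lambda^+=\lambda^-\notin V$. Hence $(ag^n)^{-1}g^-\to g^-$.

Fix a neighborhood $U'$ of $g^-$ and regard $\Ac_{U'}\subset C(O)$ as a closed subspace of $C(M_O)$. By Equation~\eqref{eqn:Theta}, for each $a\in S$ and all large $n$, the function $\Phi(T^ny_a)$ is a multiple of
$$
\Theta((ag^n)^{-1}g^-,\cdot)/\Theta(g^-,\cdot)\in\Ac_{U'}.
$$
Apply Lemma~\ref{lem:analytic} to the composition of $\Phi$ with $C(M_O)\to C(M_O)/\Ac_{U'}$. With Theorem~\ref{thm:linear}(4), we get
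$$
\Phi(v_0e^{tX}-v_0)=(1+tp)^{-k\delta}\in\Ac_{U'}\quad\text{for small }t,
$$
where $p(\eta,\lambda)=p(w(\lambda))$. Since $k\delta>0$, no binomial coefficient $\binom{-k\delta}{j}$ vanishes. So differentiating at $t=0$ gives $p^j\in\Ac_{U'}$ for all $j\ge0$. In particular, $p$ depends only on $\eta$.

By Theorem~\ref{thm:wall}, $p$ equals a constant $p_0$ on a non-empty open subset of $M$. Finitely many translates of this set cover $M$, so its projection to $\La$ is dense in some non-empty open set $V'\subset V$. Then the non-zero functional $v_0X-kp_0v_0$ vanishes on $w(V')$. This contradicts Theorem~\ref{thm:linear}(1). \qed

\section{Discrete subgroups of Lie groups}\label{sec:Lie}

In this section we prove Theorem~\ref{thm:Lie}. Let $\Msf\Asf\Nsf<\Gsf$ be a minimal parabolic subgroup, $\mathcal{F}=\Gsf/\Msf\Asf\Nsf$ the Furstenberg boundary, $\kappa:\Gsf\to\mathfrak{a}^+$ the Cartan projection, and $B:\Gsf\times\mathcal{F}\to\mathfrak{a}$ the Iwasawa cocycle. A \emph{coarse Iwasawa Patterson--Sullivan measure} for $\Ga$ is a quasi-invariant probability measure $\mu$ on $\mathcal{F}$ with $d\gamma_*\mu/d\mu\asymp e^{-\phi(B(\gamma^{-1},\cdot))}$ for some $\phi\in\mathfrak{a}^*$. Here the dimension has been absorbed into $\phi$.

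Suppose for a contradiction that such a measure is not singular to the stationary measure. For a Zariski dense discrete word hyperbolic group, Kim--Zimmer \cite[Thm. 1.15]{KZ} proved that this implies $G(x)\asymp e^{-\phi(\kappa(x))}$.

For each simple root $\alpha$, fix an irreducible representation $E_\alpha$ whose highest weight $\omega_\alpha$ is a positive multiple of the fundamental weight. Give it a Euclidean norm for which the operator norm satisfies $\log\norm{x}_\alpha=\omega_\alpha(\kappa(x))\ge0$. Write $\phi=\sum_{\alpha\in\theta}\delta_\alpha\omega_\alpha$ with all $\delta_\alpha\ne0$. Then
\begin{equation}\label{eqn:LieGreen}
G(x)\asymp\prod_{\alpha\in\theta}\norm{x}_\alpha^{-\delta_\alpha}.
\end{equation}
Since $G(x)\to0$ as $x\to\infty$, some $\delta_\alpha$ is positive.

\subsection{A formula for the Na\"im kernel}
By \cite{Benoist}, $\Ga$ contains a loxodromic element $g$. Conjugating $\Ga$ preserves Equation~\eqref{eqn:LieGreen}, so we may assume $g\in\Msf\exp(\operatorname{int}\mathfrak{a}^+)$. Let $w_\alpha\in E_\alpha$ be a highest weight vector and let $v_\alpha\in E_\alpha^*$ be non-zero and fixed by $\Nsf^-$. Put
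$$
Z=\prod_{\alpha\in\theta}\mathbb{P}(E_\alpha),\qquad z_0=([w_\alpha])_{\alpha\in\theta},\qquad J(x,z)=\prod_{\alpha\in\theta}\norm{xz_\alpha}^{-\delta_\alpha},
$$
where the $z_\alpha$ are unit vectors representing the coordinates of $z$.

Call $(\eta,z)\in\bd\times Z$ \emph{generic} if $\eta\ne g^-$ and $\ip{v_\alpha,z_\alpha}\ne0$ for all $\alpha\in\theta$. In that case $g^n(\eta,z)\to(g^+,z_0)$. The group $\Ga$ is Zariski dense and the stabilizer of $g^-$ is not. So any two points of $\bd\times Z$ can be made generic by a common element of $\Ga$. By Equation~\eqref{eqn:LieGreen}, $K(x,g^+)\asymp J(x^{-1},z_0)$. Thus Lemma~\ref{lem:GH} applies and gives a minimal set $M$.

Let $\Ga'$ be the set of $a\in\Ga\cap\Nsf^-\Msf\Asf\Nsf$ with $ag^+\ne g^-$. For $a\in\Ga'$ define $y_a\in\mathfrak{n}$ by $a\in\Nsf^-\Msf\Asf\exp(y_a)$. Since $\Ga'$ is Zariski dense, the $y_a$ are Zariski dense in $\mathfrak{n}$. Further, $y_{ag}=Ty_a$, where $T=\operatorname{Ad}(g^{-1})|_{\mathfrak{n}}$ has spectral radius less than one.

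On a compact set of generic points of $M$, define for small $y\in\mathfrak{n}$
$$
\Phi(y)(\eta,z)=\prod_{\alpha\in\theta}\left(\frac{\ip{v_\alpha e^y,z_\alpha}}{\ip{v_\alpha,z_\alpha}}\right)^{-\delta_\alpha}.
$$
By Equation~\eqref{eqn:ratio}, for $a\in\Ga'$ and all large $n$ we have, on this compact set,
\begin{equation}\label{eqn:LieTheta}
\Phi(T^ny_a)(\eta,z)=C_{a,n}\,\Theta(g^{-n}a^{-1}g^-,\eta)/\Theta(g^-,\eta)
\end{equation}
for some constant $C_{a,n}>0$.

For each simple root $\beta$, fix a non-zero root vector $X_\beta$. Note that $v_\alpha X_\beta=0$ when $\beta\ne\alpha$, because $\omega_\alpha-\beta$ is not a weight of $E_\alpha$.

\begin{lemma}\label{lem:graph}
The projection $M\to\bd$ is a homeomorphism.
\end{lemma}

\begin{proof}
It suffices to show that two generic points $(\eta,z),(\eta,z')\in M$ are equal. By Equation~\eqref{eqn:LieTheta} and Lemma~\ref{lem:analytic}, $\Phi(y)$ takes the same value at both points for all small $y$. So, with
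$$
f_\alpha(n)=\ip{v_\alpha n,z_\alpha}/\ip{v_\alpha n,z'_\alpha},
$$
the product $\prod_{\alpha\in\theta}\abs{f_\alpha}^{\delta_\alpha}$ is constant near the identity in $\Nsf$.

The right-invariant vector field given by $X_\beta$ kills $f_\alpha$ for $\alpha\ne\beta$. Since it kills the product, it also kills $f_\beta$ when $\beta\in\theta$. The $X_\beta$ generate $\mathfrak{n}$, so each $f_\alpha$ is constant. As $v_\alpha\Nsf$ spans $E_\alpha^*$, we get $z=z'$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:Lie}}
Identify $M$ with $\bd$ by Lemma~\ref{lem:graph}, and let $O$ be a compact neighborhood of $g^+$ consisting of generic points. By Equation~\eqref{eqn:LieTheta} and Lemma~\ref{lem:analytic}, $\Phi(y)\in\Ac_U$ for every neighborhood $U$ of $g^-$ and all small $y\in\mathfrak{n}$.

Fix $\alpha$ with $\delta_\alpha>0$. Since $\Gsf$ is split, $\alpha$ is real. So Lemma~\ref{lem:root} gives
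$$
\Phi(tX_\alpha)=(1+tp)^{-k\delta_\alpha},\quad\text{where}\quad p(\eta,z)=\frac{\ip{v_\alpha X_\alpha,z_\alpha}}{k\ip{v_\alpha,z_\alpha}}.
$$
Hence $p^j\in\Ac_U$ for all $j$ and $U$. By Theorem~\ref{thm:wall}, $p$ is constant on a non-empty open subset of $M$. On this subset $z_\alpha$ lies in a fixed hyperplane, because $v_\alpha X_\alpha\notin\R v_\alpha$. By minimality of $M$, finitely many hyperplanes cover $\Ga w_\alpha$. This is impossible, since $\Ga$ is Zariski dense and $E_\alpha$ is irreducible. \qed

\end{document}
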